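\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Proj}{Proj}

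\begin{document}

\title[Rationally connected Calabi--Yau varieties]{On birational models of rationally connected Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a rationally connected klt Calabi--Yau variety need not be birational to a variety of Fano type. In every odd dimension $\geq 15$ we construct such a variety whose birational class contains exactly two normal projective varieties with an effective anti-pluricanonical divisor.
\end{abstract}
\maketitle

\section{Introduction}

Complex varieties of Fano type are rationally connected, by theorems of Zhang \cite{Zha06} and Hacon--McKernan \cite{HM07}. Cascini and Gongyo \cite{CG13} asked whether the converse holds up to birational equivalence. Krylov \cite{Kry18} showed that it fails from dimension three on, and Koll\'ar \cite{Kol17} found rationally connected conic bundles that have no normal projective model on which a multiple of the anticanonical divisor is effective. A class much closer to Fano varieties is that of rationally connected \emph{Calabi--Yau varieties}, meaning projective klt varieties with $K_X\sim_\Q0$. They arise as quotients of smooth Calabi--Yau varieties \cite{KL09} and as bases of their elliptic fibrations, and they satisfy boundedness theorems modelled on those for Fano varieties \cite{CDHJS21,BDCS24,Bir23}. In dimension two they are all rational.

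It is then natural to ask whether every rationally connected Calabi--Yau variety is birational to a variety of Fano type. To our knowledge this has been open in every dimension greater than two. Koll\'ar's obstruction cannot decide it, since it excludes Calabi--Yau models as well. Pukhlikov's rigidity theorem for Fano fibrations \cite{Puk15} does apply to some Calabi--Yau \emph{pairs}, such as those on double covers of $\bP^m\times\bP^M$ branched in bidegree $(2m+2,2M)$. There, however, the boundary moves in a free linear system, whereas the boundary on a terminalization of a Calabi--Yau variety is exceptional and does not move at all. Our first result answers the question in the negative.

\begin{theorem*}[Corollary \ref{cor:main}]
In every odd dimension $\geq15$ there is a rationally connected $\Q$-factorial projective klt variety $X$ with $2K_X\sim0$ that is not birational to any variety of Fano type.
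\end{theorem*}

The variety $X$ is obtained by contracting one divisor on a smooth variety $V$, which is a double cover of the projectivized tangent bundle of a quadric $Q$. In fact we determine all the models of $X$ of non-negative anticanonical Iitaka dimension, with no assumption on their singularities beyond normality.

\begin{theorem*}[Theorem \ref{thm:models}]
Let $Y$ be a normal projective variety with $H^0(Y,-mK_Y)\neq0$ for some $m>0$, and let $Y\dashrightarrow X$ be a birational map. Then either this map or the induced map $Y\dashrightarrow V$ is an isomorphism.
\end{theorem*}

In particular, although $X$ is rationally connected, its function field carries only one Calabi--Yau pair up to crepant birational equivalence, just as for a smooth variety with trivial canonical class.

As in \cite{Kry18} and \cite{Kol17}, we use the minimal model program to replace $Y$ by a Mori fibre space. The fibres of $V\to Q$ are double spaces of index one. We control them by a theorem of Pukhlikov, and we follow his method of blowing up the base and applying inversion of adjunction \cite{Puk15}. His rigidity theorem itself does not apply. It requires that $-K_V$ be non-big over the members of every covering family of curves in the base, and here $-K_V$ is big over every line in $Q$. Our substitute is Proposition \ref{prop:vanishing}, which bounds the vanishing of a symmetric tensor on $Q$ along an exceptional divisor in terms of the discrepancy. The restriction on the dimension comes from the construction, and the case of threefolds remains open.

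\section{Preliminaries}

\subsection{Conventions}

We work over $\C$ and use the terminology of \cite{KM98}. A \emph{model} of a variety $X$ is a normal projective variety together with a birational map to $X$. A normal projective variety $Y$ is of \emph{Fano type} if there is an effective $\Q$-divisor $\Delta$ such that $(Y,\Delta)$ is klt and $-(K_Y+\Delta)$ is ample. In that case $-K_Y$ is big.

Let $U$ be a normal Gorenstein variety and $G$ a prime divisor over $U$. We write $k_G$ for the discrepancy of $G$. For a nonzero ideal $I\subseteq\sO_U$ and $c>0$, the log discrepancy of $G$ with respect to $(U,I^c)$ is $k_G+1-c\ord_G I$. A linear system $\cM$ on $U$ is \emph{mobile} if it has no fixed component, and $(U,c\cM)$ is \emph{canonical} if $c\ord_G\cM\leq k_G$ for every exceptional $G$.

A curve is \emph{movable} if it is an irreducible member of a family of curves covering the variety. By \cite[Theorem 0.2]{BDPP13}, a divisor on a smooth projective variety is pseudo-effective if and only if it has non-negative degree on every movable curve.

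\subsection{Pluricanonical forms}

Let $\omega$ be a nonzero rational $m$-canonical form on a variety $X$, where $m>0$. On each model $Y$ of $X$ put
\[
B_Y(\omega)=-\tfrac1m\Div_Y(\omega).
\]
Then $K_Y+B_Y(\omega)\sim_\Q0$, and the sub-pairs $(Y,B_Y(\omega))$ are all crepant birational to each other: the log discrepancy of a prime divisor $G$ is $1+\frac1m\ord_G\omega$. We say that $\omega$ \emph{has no zeros on $Y$} if $B_Y(\omega)\geq0$. Such forms are exactly the inverses of the nonzero elements of $H^0(Y,-mK_Y)$.

\begin{lemma}[cf.\ \cite{Kol17}]\label{lem:mfs}
Let $X$ be uniruled, and suppose that $\omega$ has no zeros on some model $Y$ of $X$. Then there is a terminal $\Q$-factorial model $X_1$ with a Mori fibre space structure $g\colon X_1\to Z$ such that $\omega$ has no zeros on $X_1$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.2]{BCHM10}, a resolution of $Y$ has a minimal model $X_0$ over $Y$. The divisor $-B_{X_0}(\omega)\sim_\Q K_{X_0}$ is nef over $Y$, and $B_{X_0}(\omega)$ pushes forward to $B_Y(\omega)\geq0$. Hence $B_{X_0}(\omega)\geq0$ by the negativity lemma \cite[Lemma 3.39]{KM98}. As $X_0$ is terminal and uniruled, $K_{X_0}$ is not pseudo-effective, so a $K_{X_0}$-MMP ends with a Mori fibre space $X_1\to Z$ by \cite[Corollary 1.3.3]{BCHM10}. This program extracts no divisors, and therefore $B_{X_1}(\omega)\geq0$.
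\end{proof}

\subsection{Singularities of pairs}

We use inversion of adjunction in the following form.

\begin{theorem}[\cite{Kaw07,EMY03}]\label{thm:ioa}
Let $U$ be a normal Gorenstein variety, let $T\subset U$ be a normal prime Cartier divisor, and let $B\geq0$ be a $\Q$-Cartier $\Q$-divisor not containing $T$. If $(T,B|_T)$ is log canonical at $x\in T$, then so is $(U,T+B)$. When $U$ and $T$ are smooth, the same holds with an additional factor $I^c$, for any ideal $I$ with $I\sO_T\neq0$.
\end{theorem}

\begin{lemma}\label{lem:surface}
Let $x$ be a point of codimension two on a smooth variety $U$, and suppose that $c\ord_xI\leq1$. Then $c\ord_GI\leq k_G$ for every prime divisor $G$ with centre $x$, and $(U,I^c)$ is log canonical at $x$.
\end{lemma}

\begin{proof}
The divisor $G$ is reached from $\operatorname{Spec}\sO_{U,x}$ by successively blowing up its centres $x=x_0,x_1,\dots,x_r$. Let $d_j$ be the order at $x_j$ of the weak transform of $I$, and let $e_j$ be the value of $\ord_G$ on the maximal ideal of $x_j$. Then $\ord_GI=\sum d_je_j$ and $k_G=\sum e_j$, while $d_j\leq d_0=\ord_xI$. This proves the first claim. The second follows, since $I$ has order at most $\ord_xI$ along each prime divisor of $U$ through $x$.
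\end{proof}

\subsection{Double spaces of index one}

\begin{definition}\label{def:admissible}
Let $F\to\bP^M$ be a double cover branched along a hypersurface of degree $2M$. We call $F$ \emph{admissible} if
\begin{enumerate}
\item $F$ is a factorial terminal variety with $\Pic F=\Z K_F$,
\item $(F,\frac1nB)$ is log canonical for all $n>0$ and all $B\in|-nK_F|$, and
\item $(F,\frac1n\cM)$ is canonical for all $n>0$ and all mobile $\cM\subseteq|-nK_F|$.
\end{enumerate}
\end{definition}

\begin{theorem}[{\cite[Theorem 2]{Puk15}}]\label{thm:pukhlikov}
Let $M\geq5$. There is an open subset of $|\sO_{\bP^M}(2M)|$, with complement of codimension at least $\frac12(M-4)(M-1)$, whose members all define admissible double covers.
\end{theorem}

After replacing this open set by the union of its translates, we may assume that it is invariant under $\operatorname{PGL}_{M+1}$.

\begin{lemma}\label{lem:fibrewise}
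Let $\pi\colon U\to S$ be a flat projective morphism to a smooth variety, whose closed fibres are admissible double covers. Let $F$ be the fibre over a closed point $t$, and let $T\subset S$ be a divisor through $t$ that is smooth at $t$. If $B\geq0$ is a $\Q$-Cartier $\Q$-divisor not containing $F$ with $B|_F\sim_\Q-K_F$, then $(U,B+\pi^*T)$ is log canonical near $F$.
\end{lemma}

\begin{proof}
Choose local coordinate hyperplanes $T=T_1,T_2,\dots,T_r$ at $t$. The preimage of each $T_1\cap\dots\cap T_j$ is flat over a smooth base with normal Gorenstein fibres, so it is normal and Gorenstein, and so is $U$. The pair $(F,B|_F)$ is log canonical by Definition \ref{def:admissible}(2). Applying Theorem \ref{thm:ioa} $r$ times, we see that $(U,B+\sum\pi^*T_j)$ is log canonical near $F$.
\end{proof}

\section{Double spaces over a quadric}

\subsection{Definitions and basic properties}

\begin{setting}\label{setting}
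Fix $M\geq7$. Let $Q\subset\bP^{M+2}$ be a smooth quadric, of dimension $M+1$, with hyperplane class $h$. Put
\[
E=\sO_Q(-1)^\perp/\sO_Q(-1)\cong T_Q(-1).
\]
This bundle has rank $M+1$ and carries a non-degenerate quadratic form. Thus $E\cong E^\vee$ and $\det E\cong\sO_Q$. Also $E(1)$ is globally generated. Let $P\to Q$ be the bundle of lines in $E$, and let $H$ be the class of the dual of the tautological subbundle. We also write $h$ and $H$ for all pullbacks of these classes.
\end{setting}

A point of $P$ is a pair $(x,\ell)$, where $\ell\subset\bP^{M+2}$ is a line tangent to $Q$ at $x$. Thus $P\subset Q\times\Gr$, where $\Gr$ is the Grassmannian of lines, and the Pl\"ucker class pulls back to $H+h$. The quadratic form on $E$ cuts out the smooth prime divisor
\[
D_P=\{(x,\ell):\ell\subset Q\}\in|2H|.
\]
A tangent line that is not contained in $Q$ meets $Q$ in one point. Hence the fibres of $P\to\Gr$ through points outside $D_P$ are single points, while $D_P$ is a union of fibres isomorphic to $\bP^1$.

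Let $R$ be a general member of the very ample linear system
\[
|2MH+2(M+1)h|=|2M(H+h)+2h|.
\]
Let $V\to P$ be the double cover branched along $R$. We write $\pi\colon V\to Q$ for the projection and $D\subset V$ for the preimage of $D_P$.

\begin{proposition}\label{prop:V}
The variety $V$ is smooth and rationally connected, $D$ is a smooth prime divisor, and $K_V\sim-H$. The morphism $\pi$ is flat and all its closed fibres are admissible.
\end{proposition}

\begin{proof}
By Bertini's theorem $R$ and $R\cap D_P$ are smooth and nonempty, so $V$ and $D$ are smooth and irreducible. Since $K_P\sim-(M+1)H-(M+1)h$, the ramification formula gives $K_V\sim-H$. Both $V\to P$ and $P\to Q$ are flat.

The divisor $R$ corresponds to a general section of
\[
\Sym^{2M}E\otimes\sO_Q(2M+2)=\Sym^{2M}(E(1))\otimes\sO_Q(2),
\]
which is globally generated. In the total space of this bundle consider the forms that are zero or lie outside the invariant open set of Theorem \ref{thm:pukhlikov}. They form a closed subset of codimension at least $\frac12(M-4)(M-1)$. For $M\geq7$ this exceeds $\dim Q=M+1$, so a general section avoids the subset. Finally, $V$ is rationally connected by \cite{GHS03}, as its base and general fibre are.
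\end{proof}

Since $2K_V+D\sim0$, there is a rational $2$-canonical form $\omega_0$ with $\Div_V(\omega_0)=-D$. Thus $B_V(\omega_0)=\frac12D$. Let
\[
V\xrightarrow{\ \varphi\ }X\longrightarrow\Gr
\]
be the Stein factorization of $V\to\Gr$.

\begin{proposition}\label{prop:X}
The morphism $\varphi$ is birational with exceptional locus $D$. The variety $X$ is rationally connected and klt of dimension $2M+1$, and $2K_X\sim0$.
\end{proposition}

\begin{proof}
The first statement follows from the description of the fibres of $P\to\Gr$. It implies that $\Div_X(\omega_0)=0$. Hence $2K_X\sim0$ and $\varphi^*K_X=K_V+\frac12D$. As $V$ and $D$ are smooth, $X$ is klt. It is rationally connected because $V$ is.
\end{proof}

\begin{lemma}\label{lem:rigid}
The only effective $\Q$-divisor on $V$ that is $\Q$-linearly equivalent to $H$ is $\frac12D$.
\end{lemma}

\begin{proof}
The divisor $D$ is covered by curves $C$ with $(H+h)\cdot C=0$ and $h\cdot C>0$. These have $H\cdot C<0$, so every member of $|2jH|$ with $j>0$ contains $D$. Since $D\sim2H$, induction on $j$ shows that $|2jH|=\{jD\}$.
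\end{proof}

\subsection{Vanishing orders of symmetric tensors}

For a section $s$ of a vector bundle, let $I(s)$ be the ideal generated by its coefficients in local frames. Call a nonzero vector $\xi\in T_xQ$ \emph{isotropic} if the line through $x$ in the direction $\xi$ lies in $Q$. The isotropic directions form a smooth quadric in the projectivization of $T_xQ$.

\begin{lemma}\label{lem:conics}
Let $n\geq0$ and $a$ be integers, let $s$ be a nonzero section of $\Sym^nE\otimes\sO_Q(a)$, and let $x\in Q$. Choose $y\in Q$ outside the tangent hyperplane at $x$ with $s(y)\neq0$. For every non-isotropic $\xi\in T_xQ$, the plane spanned by $x$, $\xi$ and $y$ cuts $Q$ in a smooth conic $C$, and
\[
\ord_x(I(s)\sO_C)\leq2a.
\]
In particular $0\leq\ord_xI(s)\leq2a$.
\end{lemma}

\begin{proof}
Represent $\xi$ by a vector orthogonal to both $x$ and $y$. The span of the three vectors is then the orthogonal sum of a hyperbolic plane and a non-isotropic line, so $C$ is smooth. It is cut out in $Q$ by $M$ hyperplanes, so its normal bundle is $\sO_{\bP^1}(2)^{\oplus M}$. As $T_C\cong\sO_{\bP^1}(2)$, we get $T_Q|_C\cong\sO_{\bP^1}(2)^{\oplus(M+1)}$. Thus $E|_C$ is trivial, and $s|_C$ is a nonzero tuple of sections of $\sO_{\bP^1}(2a)$.
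\end{proof}

The next bound is independent of $n$. The last step of its proof adapts the argument of \cite[Proposition 3]{Puk05}.

\begin{proposition}\label{prop:vanishing}
Let $s$ be a nonzero section of $\Sym^nE\otimes\sO_Q(a)$, where $n\geq0$. Then $a\geq0$, and
\[
\ord_GI(s)\leq a\,k_G
\]
for every exceptional prime divisor $G$ over $Q$.
\end{proposition}

\begin{proof}
Put $I=I(s)$. By Lemma \ref{lem:conics} we have $a\geq0$, and $I=\sO_Q$ if $a=0$. So assume that $a>0$ and that $\ord_GI>ak_G$ for some exceptional $G$. Let $W\subset Q$ be the centre of $G$.

\medskip\noindent
\textbf{Case 1.} Suppose that $W$ has codimension two. Lemma \ref{lem:surface} gives $d:=\ord_WI>a$. Let $x$ be a smooth point of $W$, so that $I\subseteq I_W^d$ near $x$. Since $\dim W=M-1>\frac12(M+1)$, there is a non-isotropic $\xi\in T_xW$. The conic $C$ of Lemma \ref{lem:conics} is tangent to $W$ at $x$. Hence $\ord_x(I\sO_C)\geq2d>2a$, a contradiction.

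\medskip\noindent
\textbf{Case 2.} Suppose that $W$ has codimension at least three, so $\dim W\leq M-2$. We first pass to a closed point. Choose a smooth birational model $Q'\to Q$ that contains $G$ and on which $I\sO_{Q'}$ is invertible. Let $G^\circ\subseteq G$ be a dense open subset that is smooth over the smooth locus of $W$ and meets no other component of $K_{Q'/Q}$ or of the divisor of $I\sO_{Q'}$. Fix a closed point $x$ in the image of $G^\circ$. The fibre of $G^\circ$ over $x$ is smooth of codimension $\dim W+1$ in $Q'$. The order of vanishing along one of its components is a divisorial valuation $v$ with centre $x$. Its log discrepancy with respect to $(Q,I^{1/a})$ is
\begin{equation}\label{eq:closedpoint}
\dim W+1+k_G-\tfrac1a\ord_GI<M-1.
\end{equation}

Next we restrict to a surface. Put $d=\ord_xI\leq2a$. Let $\Lambda$ be the space of degree $d$ initial forms of elements of $I$ at $x$, and let $\phi$ be their greatest common divisor. Choose a general $2$-dimensional subspace $\Pi\subset T_xQ$. Then $\Lambda|_\Pi\neq0$. The base points of $\Lambda|_\Pi$ on the projective line of $\Pi$ are the zeros of $\phi$, and each has multiplicity equal to the exponent in $\phi$ of the irreducible factor vanishing there. Moreover, the zero on this line of any linear factor of $\phi$ is non-isotropic, since the quadric of isotropic directions contains no hyperplane.

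Choose $y$ as in Lemma \ref{lem:conics}, and let $\Sigma$ be the intersection of $Q$ with the $\bP^3$ spanned by $x$, $\Pi$ and $y$. It is cut out in $Q$ by $M-1$ hyperplanes through $x$, and near $x$ it is a smooth surface with tangent plane $\Pi$. The ideal $J=I\sO_\Sigma$ has order $d$ at $x$. The valuation $v$ is at least $1$ on each of the hyperplanes. By \eqref{eq:closedpoint}, adding them to $(Q,I^{1/a})$ gives a pair that is not log canonical at $x$. Hence $(\Sigma,J^{1/a})$ is not log canonical at $x$, by Theorem \ref{thm:ioa}. In particular $d>a$, by Lemma \ref{lem:surface}.

Let $\Sigma'\to\Sigma$ be the blow-up of $x$, with exceptional curve $e$, and write $J\sO_{\Sigma'}=I_e^dJ'$. The crepant pullback $(\Sigma',(I_e^{d-a}J')^{1/a})$ fails to be log canonical at some point $\xi\in e$. By Lemma \ref{lem:surface} again,
\begin{equation}\label{eq:twopoints}
d+\ord_\xi J'>2a.
\end{equation}
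As $d-a\leq a$, the pair obtained by raising the coefficient of $e$ to one is not log canonical at $\xi$ either. Theorem \ref{thm:ioa} now gives $\ord_\xi(J'\sO_e)>a$. But $J'\sO_e$ is the base ideal of $\Lambda|_\Pi$. So $\xi$ is the zero of an irreducible factor of $\phi$ whose exponent is greater than $a\geq\frac12d\geq\frac12\deg\phi$. This factor must be linear, and therefore $\xi$ is non-isotropic.

The conic $C$ determined by $x$, $\xi$ and $y$ lies on $\Sigma$, and its strict transform passes through $\xi$. By \eqref{eq:twopoints} we have $\ord_x(I\sO_C)>2a$, contradicting Lemma \ref{lem:conics}.
\end{proof}

\section{Birational models with an effective anti-pluricanonical divisor}

We keep the notation of the previous section. Since we will have to blow up the base of $\pi$, we also fix the following.

\begin{setting}\label{setting:base}
Let $\mu\colon S\to Q$ be a birational morphism from a smooth projective variety. Put $V_S=V\times_QS$, and write $\pi$ also for the projection $V_S\to S$. For a divisor $L$ on $S$, let $a(L)$ be the integer with $\mu_*L\sim a(L)h$.
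\end{setting}

\begin{lemma}\label{lem:base}
The variety $V_S$ is normal and Gorenstein, and $K_{V_S/V}=\pi^*K_{S/Q}$. The prime divisors of $V_S$ that do not dominate $S$ are the pullbacks of the prime divisors of $S$. Every Weil divisor on $V_S$ is linearly equivalent to $nH+\pi^*L$ for some integer $n$ and some divisor $L$ on $S$. In particular $V_S$ is factorial.
\end{lemma}

\begin{proof}
The first two statements hold because $\pi$ is flat with integral normal Gorenstein fibres, and the relative dualizing sheaf commutes with base change. Over a dense open subset of $S$ the variety $V_S$ is smooth. There a divisor restricts to a constant multiple of $H$ on the fibres, by Definition \ref{def:admissible}(1). By the seesaw principle it is linearly equivalent to this multiple of $H$ plus a divisor that does not dominate $S$.
\end{proof}

We need two propositions for the main theorem. The first takes the place of the condition on covering families in \cite{Puk15}.

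\begin{proposition}\label{prop:key}
In Setting \ref{setting:base}, suppose that $|nH+\pi^*L|\neq\emptyset$, where $n>0$. Then
\[
(L+nK_{S/Q})\cdot C\geq0
\]
for every movable curve $C\subset S$. If equality holds, then $K_{S/Q}\cdot C=0$ and $a(L)=0$. If $nH+\pi^*L$ is big, then so is $L+nK_{S/Q}$.
\end{proposition}

\begin{proof}
As $V_S$ is a double cover of $P\times_QS$, we have
\begin{equation}\label{eq:push}
\pi_*\sO_{V_S}(nH)=\mu^*\Sym^nE\ \oplus\ \mu^*\bigl(\Sym^{n-M}E\otimes\sO_Q(-M-1)\bigr),
\end{equation}
where the second summand is zero if $n<M$. So there are integers $0\leq n'\leq n$ and $b\geq0$ and a nonzero section $s'$ of $\mu^*\Sym^{n'}E\otimes\sO_S(L-bh)$.

Put $a=a(L)$ and write $L\sim ah-\sum z_iG_i$, where the $G_i$ are the $\mu$-exceptional prime divisors. Then $s'$ comes from a section $s$ of $\Sym^{n'}E\otimes\sO_Q(a-b)$ with $\ord_{G_i}I(s)\geq z_i$. Proposition \ref{prop:vanishing} gives $a\geq b\geq0$ and $z_i\leq ak_{G_i}$. Hence $L-a(h-K_{S/Q})$ is linearly equivalent to an effective divisor. On the other hand, $(\Sym^{n'}E)^\vee\otimes\sO_Q(n')$ is globally generated. Pairing $s'$ with a general section of it shows that $L+(n'-b)h$, and hence $L+nh$, is linearly equivalent to an effective divisor.

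Put $\delta=h\cdot C>0$ and $\kappa=K_{S/Q}\cdot C\geq0$. We have shown that
\[
L\cdot C\geq a(\delta-\kappa)\qquad\text{and}\qquad L\cdot C\geq-n\delta.
\]
If $\delta<\kappa$, the second inequality gives $L\cdot C+n\kappa>0$. If $\delta\geq\kappa$, the first gives $L\cdot C+n\kappa\geq a(\delta-\kappa)+n\kappa\geq0$, and equality forces $\kappa=0$ and $a=0$. This proves the first two claims. In particular $L+nK_{S/Q}$ is pseudo-effective.

Finally, suppose that $nH+\pi^*L$ is big, and let $A$ be an ample divisor on $S$. Then $|jnH+\pi^*(jL-A)|\neq\emptyset$ for some $j>0$. By what we have proved, $j(L+nK_{S/Q})-A$ is pseudo-effective, so $L+nK_{S/Q}$ is big.
\end{proof}

\begin{proposition}\label{prop:rigidity}
Let $X_1$ be a terminal $\Q$-factorial model of $V$ with a Mori fibre space structure $g\colon X_1\to Z$. Then $\C(Z)=\C(Q)$ as subfields of $\C(V)$, and every prime divisor of $V$ that dominates $Q$ is also a divisor on $X_1$.
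\end{proposition}

\begin{proof}
Choose a very ample divisor $H_1\sim-n_1K_{X_1}+g^*A$, with $n_1>0$ and $A$ ample on $Z$ (or $A=0$ if $Z$ is a point). The strict transform of $|H_1|$ on $V$ lies in some $|nH+ah|$, and $n>0$ since it defines a birational map. It corresponds to a space of sections of the vector bundle $\pi_*\sO_V(nH)\otimes\sO_Q(a)$. Choose $\mu\colon S\to Q$ as in Setting \ref{setting:base} such that the ideal generated by the coefficients of all these sections becomes invertible. Dividing by this ideal, we obtain a linear system
\[
\cM\subseteq|nH+\pi^*L|
\]
on $V_S$ whose base locus contains no fibre of $\pi$. It has no fixed component, so it is the strict transform of $|H_1|$.

We claim that $(V_S,\frac1n\cM)$ is canonical. Let $G$ be an exceptional prime divisor over $V_S$. If $G$ dominates $S$, then $\frac1n\ord_G\cM\leq k_G$ by Definition \ref{def:admissible}(3), since $\cM$ restricts to a mobile system on a general fibre. Otherwise let $t$ be a general closed point of the image of $G$ in $S$. Near $t$ this image lies in a smooth divisor $T$. Choose $N_t\in\cM$ not containing the fibre over $t$. By Lemma \ref{lem:fibrewise}, the pair $(V_S,\frac1nN_t+\pi^*T)$ is log canonical near that fibre. Therefore
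\[
k_G+1-\tfrac1n\ord_G\cM\geq k_G+1-\tfrac1n\ord_GN_t\geq\ord_G\pi^*T\geq1,
\]
which proves the claim.

Let $p\colon W\to V_S$ and $r\colon W\to X_1$ be a common resolution, and put $N=r^*H_1$ and $\Theta=K_{S/Q}+\frac1nL$. The divisor $nH+\pi^*L$ is big, so $\Theta$ is big by Proposition \ref{prop:key}. We have
\begin{align}
K_W+\tfrac1nN&\sim_\Q p^*\pi^*\Theta+G_p,\label{eq:nf1}\\
K_W+\tfrac1{n_1}N&\sim_\Q\tfrac1{n_1}r^*g^*A+G_r.\label{eq:nf2}
\end{align}
Here $G_p$ is effective and $p$-exceptional, by the claim. The divisor $G_r$ is effective, and since $X_1$ is terminal its components are exactly the $r$-exceptional divisors.

Pushing \eqref{eq:nf1} forward to $X_1$, we see that $K_{X_1}+\frac1nH_1$ is $\Q$-linearly equivalent to an effective divisor. Restricting to a general fibre of $g$ gives $n\leq n_1$. Similarly, pushing \eqref{eq:nf2} forward to $V_S$ and restricting to a general fibre of $\pi$ gives $n\geq n_1$. So $n=n_1$.

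For large and divisible $j$, consider the subfield of $\C(V)$ generated by the ratios of sections of $j(K_W+\frac1nN)$. It equals $\C(Q)$ by \eqref{eq:nf1}, because $\Theta$ is big, and it equals $\C(Z)$ by \eqref{eq:nf2}. This proves the first statement.

Thus $W\to S$ and $W\to Z$ have the same general fibre $W_t$, and $G_p|_{W_t}\sim_\Q G_r|_{W_t}$. Both divisors are effective, and the first is exceptional over $\pi^{-1}(t)$, so they are equal. Hence every $r$-exceptional divisor that dominates $S$ is $p$-exceptional, which is the second statement.
\end{proof}

\begin{theorem}\label{thm:form}
Let $\omega$ be a nonzero rational $m$-canonical form that has no zeros on some model of $V$. Then $m$ is even and $\omega$ is a constant multiple of $\omega_0^{m/2}$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:mfs}, there is a terminal $\Q$-factorial model $X_1$ with a Mori fibre space structure $g\colon X_1\to Z$ such that $B_1:=B_{X_1}(\omega)\geq0$. By Proposition \ref{prop:rigidity}, we can choose $\mu\colon S\to Q$ as in Setting \ref{setting:base} such that the equality $\C(Q)=\C(Z)$ is induced by a birational morphism $\nu\colon S\to Z$. Using Lemma \ref{lem:base}, write
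\[
B_{V_S}(\omega)=B+\pi^*\Gamma,
\]
where every component of $B$ dominates $S$ and $\Gamma$ is a $\Q$-divisor on $S$. The components of $B$ are divisors on $X_1$ by Proposition \ref{prop:rigidity}, so $B\geq0$. Moreover,
\begin{equation}\label{eq:classB}
B\sim_\Q H-\pi^*(K_{S/Q}+\Gamma).
\end{equation}

We first show that $\nu_*\Gamma\geq0$. Let $T\subset S$ be a prime divisor that is not $\nu$-exceptional, and let $c$ be its coefficient in $\Gamma$. We work over a neighbourhood of the generic point of $T$ on which $\nu$ is an isomorphism. The divisor $B$ does not contain the fibre over a general point of $T$. By Lemma \ref{lem:fibrewise}, after shrinking the neighbourhood, the pair
\[
\bigl(V_S,\,B_{V_S}(\omega)+(1-c)\pi^*T\bigr)=(V_S,\,B+\pi^*T)
\]
is log canonical. It is crepant birational to $(X_1,B_1+(1-c)g^*T)$, whose coefficients are therefore at most one. Since $B_1\geq0$ and $g^*T$ is a nonzero effective Cartier divisor, we get $c\geq0$.

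Let $C\subset S$ be the preimage of a general complete intersection curve of very ample divisors on $Z$. It is movable, and a prime divisor of $S$ has degree zero on $C$ if and only if it is $\nu$-exceptional. Thus $\Gamma\cdot C\geq0$. Now choose $n>0$ such that $L=-n(K_{S/Q}+\Gamma)$ is integral and $nB\in|nH+\pi^*L|$, which is possible by \eqref{eq:classB}. Proposition \ref{prop:key} gives
\[
-n\,\Gamma\cdot C=(L+nK_{S/Q})\cdot C\geq0.
\]
So equality holds, and hence $K_{S/Q}\cdot C=0$ and $a(L)=0$. As $\nu_*\Gamma$ and $K_{S/Q}$ are effective, both $\Gamma$ and $K_{S/Q}$ are $\nu$-exceptional.

Since $a(L)=0$, the pushforward of $B$ to $V$ is $\Q$-linearly equivalent to $H$. By Lemma \ref{lem:rigid} it equals $\frac12D$. The divisor $D$ contains no fibre of $\pi$, so its strict transform on $V_S$ is its pullback. It follows that $B_{V_S}(\omega_0)=B-\pi^*K_{S/Q}$. The rational function $f=\omega^2/\omega_0^m$ therefore satisfies
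\[
\Div_{V_S}(f)=-2m\,\pi^*(\Gamma+K_{S/Q}).
\]
So $f$ is constant on the general fibres of $\pi$, and lies in $\C(S)=\C(Z)$. Its divisor on $S$ is $\nu$-exceptional, so it has no zeros or poles on $Z$ and is constant. Finally $2\ord_D\omega=m\ord_D\omega_0=-m$, so $m$ is even.
\end{proof}

\begin{theorem}\label{thm:models}
Let $Y$ be a model of $X$ with $H^0(Y,-mK_Y)\neq0$ for some $m>0$. Then one of the birational maps $Y\dashrightarrow X$ and $Y\dashrightarrow V$ is an isomorphism.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:form}, the form $\omega_0$ has no zeros on $Y$. So every prime divisor of $Y$ has log discrepancy at most one with respect to $(V,\frac12D)$. Since $V$ and $D$ are smooth, an exceptional prime divisor $G$ over $V$ satisfies $\ord_GD\leq k_G$, and its log discrepancy is at least $1+\frac12k_G>1$. Hence every prime divisor of $Y$ is a divisor on $V$.

Let $A$ be a general very ample divisor on $Y$, and let $A_V$ be its strict transform on $V$. Since $A$ is general, $A_V$ is also the pushforward of the pullback of $A$ to a common resolution, so $H^0(Y,jA)\subseteq H^0(V,jA_V)$ for all $j\geq0$. The opposite inclusion holds by the previous paragraph. Thus
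\[
Y=\Proj\bigoplus_{j\geq0}H^0(V,jA_V).
\]
By Lemma \ref{lem:base} we can write $A_V\sim n(H+h)+bh$, and $n>0$ because $A_V$ is big. As $A_V$ does not contain $D$, it has non-negative degree on a general curve contracted by $\varphi$, so $b\geq0$. If $b>0$, then $A_V$ is ample, since $V\to Q\times\Gr$ is finite, and $Y=V$. If $b=0$, then $A_V$ is the pullback of an ample divisor on $X$, and $Y=X$.
\end{proof}

\begin{corollary}\label{cor:main}
For every $M\geq7$, the variety $X$ is a rationally connected $\Q$-factorial projective klt variety of dimension $2M+1$ and Picard number one, with $2K_X\sim0$. It has the following properties.
\begin{enumerate}
\item No model of $X$ has big anticanonical divisor. In particular, $X$ is not birational to a variety of Fano type.
\item If $Y$ is a model of $X$ and $\Delta\geq0$ is a $\Q$-divisor with $K_Y+\Delta\sim_\Q0$, then $(Y,\Delta)$ is $(X,0)$ or $(V,\frac12D)$.
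\item Every birational self-map of $X$ is an automorphism.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma \ref{lem:base}, the group $\Cl(X)=\Cl(V)/\Z D$ has rank one. Together with Proposition \ref{prop:X}, this gives the first statement. Theorem \ref{thm:form} shows that $h^0(Y,-mK_Y)\leq1$ for every model $Y$ and every $m>0$, which proves (1). Part (2) follows from Theorems \ref{thm:form} and \ref{thm:models}. For (3), apply Theorem \ref{thm:models} to the model given by the self-map, and note that $X\not\cong V$ since $K_V$ is not torsion.
\end{proof}

We used the assumption $M\geq7$ to make every fibre of $\pi$ admissible, and our argument says nothing in small dimensions.

\begin{question}
Is every rationally connected klt Calabi--Yau threefold birational to a variety of Fano type?
\end{question}

\begin{thebibliography}{CDHJS21}

\bibitem[BCHM10]{BCHM10}
C.~Birkar, P.~Cascini, C.~D.~Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

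\bibitem[BDCS24]{BDCS24}
C.~Birkar, G.~Di~Cerbo, and R.~Svaldi, \emph{Boundedness of elliptic Calabi--Yau varieties with a rational section}, J. Differential Geom. \textbf{128} (2024).

\bibitem[BDPP13]{BDPP13}
S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem[Bir23]{Bir23}
C.~Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[CDHJS21]{CDHJS21}
W.~Chen, G.~Di~Cerbo, J.~Han, C.~Jiang, and R.~Svaldi, \emph{Birational boundedness of rationally connected Calabi--Yau 3-folds}, Adv. Math. \textbf{378} (2021), 107541.

\bibitem[CG13]{CG13}
P.~Cascini and Y.~Gongyo, \emph{On the anti-canonical ring and varieties of Fano type}, Saitama Math. J. \textbf{30} (2013), 27--38.

\bibitem[EMY03]{EMY03}
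L.~Ein, M.~Musta\c{t}\u{a}, and T.~Yasuda, \emph{Jet schemes, log discrepancies and inversion of adjunction}, Invent. Math. \textbf{153} (2003), 519--535.

\bibitem[GHS03]{GHS03}
T.~Graber, J.~Harris, and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[HM07]{HM07}
C.~D.~Hacon and J.~McKernan, \emph{On Shokurov's rational connectedness conjecture}, Duke Math. J. \textbf{138} (2007), 119--136.

\bibitem[Kaw07]{Kaw07}
M.~Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. \textbf{167} (2007), 129--133.

\bibitem[KL09]{KL09}
J.~Koll\'ar and M.~Larsen, \emph{Quotients of Calabi--Yau varieties}, Algebra, arithmetic, and geometry: in honor of Yu.~I.~Manin, Vol.~II, Progr. Math., vol.~270, Birkh\"auser, 2009, pp.~179--211.

\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics, vol.~134, Cambridge University Press, 1998.

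\bibitem[Kol17]{Kol17}
J.~Koll\'ar, \emph{Conic bundles that are not birational to numerical Calabi--Yau pairs}, \'Epijournal G\'eom. Alg\'ebrique \textbf{1} (2017), Art.~1.

\bibitem[Kry18]{Kry18}
I.~Krylov, \emph{Rationally connected non-Fano type varieties}, Eur. J. Math. \textbf{4} (2018), 335--355.

\bibitem[Puk05]{Puk05}
A.~V.~Pukhlikov, \emph{Birational geometry of Fano direct products}, Izv. Math. \textbf{69} (2005), 1225--1255.

\bibitem[Puk15]{Puk15}
A.~V.~Pukhlikov, \emph{Birationally rigid Fano fibre spaces. II}, Izv. Math. \textbf{79} (2015), 809--837.

\bibitem[Zha06]{Zha06}
Q.~Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. \textbf{590} (2006), 131--142.

\end{thebibliography}

\end{document}
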